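\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}

\title{Realizing Gevrey series as normal forms of analytic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study which formal series occur as normal forms of analytic systems. For perturbations of size $\ep^2$ of a quasiperiodic motion with $d$ frequencies $\omega+\ep v$, the classical estimates provide, for almost every $(\omega,v)$, a normal form that is Gevrey of each order $s>d$. We prove a converse: if $d\geq 22$, {\em every} formal normal form of Gevrey order $s<d-3$ is the normal form of a real analytic system. Six frequencies are enough for perturbations of higher order in $\ep$. The result holds for vector fields and for Hamiltonians, and the prescribed normal form need not be integrable. It follows that the averaged systems of analytic problems with Diophantine frequencies are, up to formal changes of variables, exactly the Gevrey series. We also obtain analytic Hamiltonians with a prescribed divergent Birkhoff normal form at a Diophantine torus.
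\end{abstract}

\medskip
\noindent{\bf Keywords and sentences:} Normal forms, averaging, formal invariants, Hamiltonian problems, Gevrey series, Borel--Ritt theorem, resonances, convex integration.

\section{Introduction}

This paper deals with the inverse problem of normal form theory: given a formal series, is there an analytic system that has it as a normal form? We consider real systems
\begin{equation}\label{eq:intro}
\frac{d}{dt}y=\ep^2 f(y,\theta,\ep),\qquad \frac{d}{dt}\theta=\omega+\ep v+\ep^2 g(y,\theta,\ep),
\end{equation}
where $\theta$ consists of $d$ angles and the constant vector $v$ is a detuning. For almost every $(\omega,v)$, a formal change of variables removes the angles from an analytic system (\ref{eq:intro}), and the coefficient of $\ep^n$ in the resulting normal form is bounded by $C^{n+1}n!^s$ for each $s>d$. We show that, if $d\geq22$, {\em every} formal system (\ref{eq:intro}) that is independent of $\theta$ and obeys such a bound with $s<d-3$ is a normal form of an analytic system. The same is true for Hamiltonian problems, and $d=6$ suffices when $\ep^2$ is replaced by a higher power. This is an analogue for normal forms of the theorems of Borel and Ritt on prescribed asymptotic expansions.

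The question is prompted by the work of Murua and Sanz-Serna \cite{mss}, who compute normal forms and formal invariants by means of word series with universal coefficients. One would like to know what kind of series such algorithms produce from analytic data. Upper bounds are well understood \cite{rs}, \cite{mp}, \cite{cms}. Eliasson asked whether the Birkhoff normal form itself, as distinct from the change of variables, may diverge. P\'erez-Marco \cite{pm} proved that, for given frequencies, it either always converges or generically diverges. Divergent examples were given by Gong \cite{gong} and Fayad \cite{fayad}, and Krikorian \cite{kri} established generic divergence. With few frequencies, perturbation series have a fine structure that growth estimates do not detect, such as resurgence \cite{sauzin} or quasianalytic dependence on the frequency \cite{kamcurve}, and this raises the hope of summing them. Our results show that no such structure is shared by all problems with many frequencies: any property common to their normal forms is a property of all Gevrey series of order less than $d-3$.

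Section 2 describes the problems and the arithmetic hypothesis. Section 3 introduces our main tool, a family of norms obtained by writing a power series as a superposition of geometric series with real poles. In Section 4 we show how to trade part of a divergent series for an exponentially small analytic forcing. The main results are in Section 5. After recalling the upper bound (Theorem~\ref{th:upper}), we prove the realization theorem (Theorem~\ref{th:main}) and apply it to averaged systems (Theorem~\ref{th:iff}) and to Birkhoff normal forms (Theorem~\ref{th:bnf}).

Several ingredients have antecedents. The closest is \cite{fayad}, where a frequency that depends on a conserved action produces poles in the second order terms of the normal form; frequencies of that kind are also used in \cite{efk} and \cite{ff}. Those constructions rely on special, explicitly solvable systems. They give divergent normal forms in \cite{fayad} and particular polynomial ones in \cite{ff}. We know of no earlier result that realizes all the series of a divergent growth class. (A different inverse problem, for billiards with a given convergent normal form, is studied in \cite{koval}.) Representing arbitrary sequences as moments of signed densities is classical \cite{boas}, \cite{duran}. Generating Lie brackets through oscillations is standard in control theory \cite{liu}, and cancelling an error by the quadratic effect of ever faster oscillations is the idea of Nash \cite{nash}. The difficulty here is that our oscillations have to be analytic. Their amplitudes are then exponentially small, and their linear interaction with the rest of the system threatens to swamp the quadratic effect. The starred norms of Section~\ref{ss:norms} are designed to control that interaction.

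We do not claim that the numbers $22$, $6$ and $d-3$ are optimal. Remark~\ref{rem:limits} discusses what is left open.

\section{Perturbed problems}

\subsection{Preliminaries}

Let $\theta\in\R^d/2\pi\Z^d$ and $y\in\R^D$, $D\geq1$. We treat two settings at once and use the word {\em field} in both.

\begin{example}\em\label{ex:vf}
Fields are vector fields in $(y,\theta)$, with the bracket $[Y,Z]=Z'Y-Y'Z$, and $L=(\omega+\ep v)\cdot\partial_\theta$. Perturbations of $L$ without $\theta$-components describe quasiperiodically forced systems. All our constructions preserve this subclass.
\end{example}

\begin{example}\em\label{ex:ham}
Here $y=(a,z',z'')$, where $a\in\R^d$ contains the actions conjugate to $\theta$, and $z'$, $z''$ are further conjugate variables, absent if $D=d$. Fields are Hamiltonian functions, $L=(\omega+\ep v)\cdot a$ and
\[
[Y,Z]=\partial_aY\cdot\partial_\theta Z-\partial_\theta Y\cdot\partial_aZ+\partial_{z'}Y\cdot\partial_{z''}Z-\partial_{z''}Y\cdot\partial_{z'}Z .
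\]
\end{example}

For $0<\sigma\leq1$, let $E_\sigma$ be the Banach space of bounded holomorphic maps on the Euclidean ball of radius $1+\sigma$ in $\C^D$, with the supremum norm $|\cdot|_\sigma$. The values lie in $\C^{D+d}$ in Example~\ref{ex:vf} and in $\C$ in Example~\ref{ex:ham}. Given a norm $|k|$ on $\R^d$, we set
\[
|Z|_\sigma=\sum_{k\in\Z^d}e^{\sigma|k|}|Z_k|_\sigma\qquad\mbox{for}\qquad Z=\sum_{k\in\Z^d}e^{ik\cdot\theta}Z_k(y).
\]
The mean $Z_0$ is denoted by $\langle Z\rangle$. A bar indicates the holomorphic extension of the complex conjugate taken at real arguments, and $Z$ is real if $\bar Z=Z$. Cauchy's estimates give
\begin{equation}\label{eq:bracket}
|[Y,Z]|_\sigma\leq\frac{C\,|Y|_{\sigma'}|Z|_{\sigma''}}{(\sigma'-\sigma)(\sigma''-\sigma)},\qquad \sigma<\sigma',\sigma''.
\end{equation}
Write $\ad_\chi=[\chi,\cdot]$. Using (\ref{eq:bracket}) at the widths $\sigma-\delta/2-j\delta/(2n)$, $j=1,\dots,n$, with $\chi$ always measured at width $\sigma$, we find
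\begin{equation}\label{eq:lie}
|\ad_\chi^nZ|_{\sigma-\delta}\leq n!\,\big(C\delta^{-2}|\chi|_\sigma\big)^n|Z|_\sigma .
\end{equation}

A {\em formal field} is a series $Z=\sum_n\ep^nZ^{(n)}$ with $|Z^{(n)}|_\sigma<\infty$ for all $n$ and some fixed $\sigma$. It is {\em Gevrey of order $s$} if $|Z^{(n)}|_\sigma\leq C^{n+1}n!^s$, and {\em analytic} if this holds with $s=0$. Two real formal fields are {\em equivalent} if $Z'=\exp(\ad_\chi)Z$ for a real formal field $\chi=O(\ep)$. The change of variables involved is the time-one flow of $\chi$, which is symplectic in Example~\ref{ex:ham}. By the Baker--Campbell--Hausdorff (BCH) formula this is an equivalence relation. A {\em normal form} of $Z$ is an equivalent field that does not depend on $\theta$.

The vector $\omega$ will always be nonresonant. If $Z$ and $Z'=\exp(\ad_\chi)Z$ are both of the form $L+O(\ep^2)$ and independent of $\theta$, then $\chi$ is also independent of $\theta$. Indeed, the lowest order term of $\chi-\langle\chi\rangle$ would be annihilated by $\omega\cdot\partial_\theta$. In Example~\ref{ex:ham} with $D=d$ the normal form is therefore unique. It expresses the energy in terms of the $d$ formal invariants that continue the actions, cf.\ \cite[Section 5]{mss}.

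Two identities will be used repeatedly. For $k\neq0$,
\begin{equation}\label{eq:divisor}
[L,e^{ik\cdot\theta}U(y)]=i(k\cdot\omega)(1-x_k\ep)\,e^{ik\cdot\theta}U(y),\qquad x_k=-\frac{k\cdot v}{k\cdot\omega},
\end{equation}
and, if $[\chi,L]=Q$,
\begin{equation}\label{eq:exp}
\exp(\ad_\chi)(L+Z)=L+Z+Q+\sum_{n\geq1}\ad_\chi^n\Big(\frac{Z}{n!}+\frac{Q}{(n+1)!}\Big).
\end{equation}

The next result shows that a single harmonic can generate any mean field.

\begin{proposition}\label{prop:square}
If $k\in\Z^d\setminus\{0\}$ and $G\in E_\sigma$ is real, there is a field $u=e^{ik\cdot\theta}U(y)$ with
\[
i[u,\bar u]=G,\qquad |U|_\sigma^2\leq C|k|\,|G|_\sigma .
\]
\end{proposition}
\begin{proof} We may assume that $G\neq0$. Let $|k|_2$ be the Euclidean norm.

In Example~\ref{ex:vf} take $U=\lambda\,\partial_{y_1}+iV$, with $V$ real and $\lambda^2=16|k|_2|G|_\sigma$. If $V^\theta$ is the $\theta$-component of $V$, then
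$i[u,\bar u]=2\lambda\,\partial V/\partial y_1+2(k\cdot V^\theta)V$. It is thus enough to solve
\[
V=\frac1\lambda\int_0^{y_1}\Big(\frac G2-(k\cdot V^\theta)V\Big)\,dy_1 .
\]
Since $|y_1|\leq2$, the right-hand side maps the set of real $V$ with $|V|_\sigma\leq2|G|_\sigma/\lambda$ into itself, with Lipschitz constant $1/2$. Its fixed point gives $|U|_\sigma\leq2\lambda$, and $V^\theta=0$ if $G^\theta=0$.

In Example~\ref{ex:ham}, for real $U$ we have $i[u,\bar u]=k\cdot\partial_a(U^2)$. Let $V$ solve $k\cdot\partial_aV=G$ and vanish on $k\cdot a=0$. Then $|V|_\sigma\leq2|G|_\sigma$, and we take $U=(4|G|_\sigma+V)^{1/2}$.
\end{proof}

\subsection{The frequencies}

From now on $d\geq6$, unless otherwise stated. The first part of the following hypothesis bounds the divisors from below. The second guarantees that resonances are plentiful.

\begin{assumption}\label{ass}
For each $\beta\in\{1/10,1/11,\dots\}$ there is $C_0\geq1$ such that, with $\nu=d-3-7\beta$:
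\begin{itemize}
\item[(i)] $|k\cdot\omega|\geq C_0^{-1}|k|_\infty^{-(d-1+\beta)}$ for all $k\in\Z^d\setminus\{0\}$.
\item[(ii)] For each sufficiently large integer $K$ and all $b,b'\in[-K,K]$, there is $k\in\Z^d$ with
\[
k_1=K,\quad |k|_\infty\leq C_0K,\quad |k\cdot\omega-b|\leq K^{-\nu-3\beta},\quad |k\cdot v-b'|\leq K^{-3\beta}.
\]
\end{itemize}
\end{assumption}

\begin{proposition}\label{prop:ae}
Almost every $(\omega,v)\in\R^{2d}$ satisfies Assumption~\ref{ass}.
\end{proposition}
\begin{proof} It is enough to consider one value of $\beta$, and (i) is classical. Put $n=d-1$. We use the transference theorem \cite{ban}: the covering radius of a lattice in $\R^n$, multiplied by the length of the shortest nonzero vector of the dual lattice, is at most $n/2$.

Let $B_K\subset\R^n$ be the centred box with half-sides $K^{-\nu-3\beta},K^{-3\beta},K,\dots,K$, whose product is $K^\beta$. Let $B_K^*$ be the centred box whose half-sides are $n$ times their reciprocals. Rescaling $B_K$ to a cube, we see that, for an invertible matrix $A$, the lattice $A\Z^n$ meets every translate of $B_K$ provided that $A^{-T}\Z^n\cap B_K^*=\{0\}$.

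The boxes $B^*_K$, $2^j\leq K<2^{j+1}$, lie in one box $\tilde B_j$ of volume $\leq C2^{-j\beta}$ and diameter $\leq C2^{jd}$. Let $A^{-T}$ range over a compact set of invertible matrices. For $l\in\Z^n\setminus\{0\}$, the matrices with $A^{-T}l\in\tilde B_j$ form a set of measure $\leq C2^{-j\beta}|l|_\infty^{-n}$, as one sees by integrating first over the column that multiplies the largest entry of $l$. That set is empty unless $|l|_\infty\leq C2^{jd}$. Summation over $l$ gives the bound $Cj2^{-j\beta}$, which is summable in $j$. By the Borel--Cantelli lemma, for almost every $A$ and all large $K$, $A\Z^n$ meets every translate of $B_K$.

By Fubini's theorem, for almost every $(\omega,v)$ there is such an $A$ with first rows $(\omega_2,\dots,\omega_d)$ and $(v_2,\dots,v_d)$. The translate centred at $(b-K\omega_1,b'-Kv_1,0,\dots,0)$ then provides $(k_2,\dots,k_d)$.
\end{proof}

Once $\beta$ has been chosen, we use the norm
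\[
|k|=\max\big(|k_1|,\,|k_2|/C_0,\dots,|k_d|/C_0\big),
\]
so that the vectors in (ii) have $|k|=K$.

\section{Resolvent series}

\subsection{Definition of resolvent series}

Fix $\beta$ and $\nu$ as in Assumption~\ref{ass} and put
\[
\kappa=\frac{1+\beta}{\nu},\qquad\gamma=\frac{1+\beta}{1+2\beta},
\]
so that $0<\kappa<\gamma<1$. With each integer $K\geq2$ we associate two lengths and a weight on $\R$:
\[
\Lambda=K^\nu,\qquad h=K^{\nu-1-2\beta},\qquad W_K(x)=\exp\big((|x|^\kappa-\Lambda^\kappa)_+\big).
\]
{\em Constants $C$ never depend on $K$.} The increment of $\log W_K$ over an interval of length $h|u|$ is at most $\Lambda^\kappa\big((1+h|u|/\Lambda)^\kappa-1\big)$. Since $(1+\xi)^\kappa-1\leq\min(\xi,\xi^\kappa)\leq \xi^\gamma$ for $\xi\geq0$, and $\Lambda^\kappa(h/\Lambda)^\gamma=1$, we have
\begin{equation}\label{eq:weight}
W_K(x+hu)\leq W_K(x)\,e^{|u|^\gamma}.
\end{equation}

For real $x$, let $r_x=(1-x\ep)^{-1}=\sum_nx^n\ep^n$.

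\begin{definition}
Let $\varphi=\sum_n\ep^n\varphi^{(n)}$ have coefficients in a Banach space $E$. A density of $\varphi$ is a function $m:\R\to E$ such that $\varphi=\int r_x\,m(x)\,dx$, that is, $\varphi^{(n)}=\int x^nm(x)\,dx$ (Bochner integral) for all $n$. We set
\[
\N_K(\varphi)=\inf_m\int|m(x)|\,W_K(x)\,dx
\]
and call $\varphi$ a {\em resolvent series} if this is finite.
\end{definition}

From $|x|^n\leq C_n\Lambda^nW_K(x)$ we obtain
\begin{equation}\label{eq:coef}
|\varphi^{(n)}|\leq C_n\Lambda^n\N_K(\varphi).
\end{equation}
Thus $\N_K$ is a norm. By adding densities, a sum that is absolutely convergent for $\N_K$ converges both in norm and coefficient by coefficient.

\subsection{Operations with resolvent series}

\begin{proposition}\label{prop:ops} Let $x$, $z$, $x_0$ be real.
\begin{itemize}
\item[(a)] $\N_K(r_x)\leq CW_K(x)$ and $\N_K(\ep r_xr_z)\leq Ch^{-1}\max\big(W_K(x),W_K(z)\big)$.
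\item[(b)] $\N_K(\ep\varphi\varphi')\leq Ch^{-1}\N_K(\varphi)\N_K(\varphi')$, for any bilinear product of norm $\leq 1$ between the coefficient spaces.
\item[(c)] Each resolvent series may be written as $\varphi=(1-x_0\ep)\tilde\varphi+c$, with $c\in E$ and
\[
\N_K(\tilde\varphi)+|c|\leq C(1+|x_0|/h)\,\N_K(\varphi).
\]
\item[(d)] $\N_K(\ep^n)\leq C^{n+1}n!^{-s_\beta}$, where $s_\beta=(\nu-\beta)/(1+\beta)$.
\end{itemize}
\end{proposition}
\begin{proof} Choose a real even function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$, and such that
\[
\int\big(|\psi(u)|+|\psi'(u)|\big)\,e^{|u|^\gamma}du<\infty .
\]
This is possible because $\gamma<1$: take as the transform a cutoff function whose $n$-th derivative is bounded by $C^{n+1}n!^{1/\gamma'}$, $\gamma<\gamma'<1$ \cite[Section 1.3]{hor}. Put $\psi_\lambda(u)=\psi(u/\lambda)/\lambda$. As $\psi$ has integral $1$ and all its higher moments vanish, $\psi_\lambda(\cdot-x)$ is a density of $r_x$ for each $\lambda>0$.

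(a) Take $\lambda=h$ and apply (\ref{eq:weight}) to get the first bound. The resolvent identity
\begin{equation}\label{eq:resolvent}
r_x-r_z=(x-z)\,\ep r_xr_z
\end{equation}
shows that $\ep r_xr_z$ has the density
\[
m_{x,z}(u)=-\int_0^1\psi_h'\big(u-\xi x-(1-\xi)z\big)\,d\xi ,
\]
and by continuity this remains true for $x=z$. Now use (\ref{eq:weight}) and the fact that $W_K$ increases with $|x|$.

(b) If $m$, $m'$ are densities of $\varphi$, $\varphi'$, then $\iint m_{x,z}(\cdot)\,m(x)m'(z)\,dx\,dz$ is a density of $\ep\varphi\varphi'$. The bound follows from that for $m_{x,z}$, because $W_K\geq1$.

(c) We have the identities
\begin{align*}
r_x&=(1-x_0\ep)\,\frac{x}{x-x_0}\,r_x-\frac{x_0}{x-x_0},\\
r_x&=(1-x_0\ep)\,\big(r_x+x_0\,\ep r_xr_{x_0}\big).
\end{align*}
Integrate them against a density of $\varphi$, using the first where $|x-x_0|\geq h$ and the second elsewhere. In the first both fractions are bounded by $1+|x_0|/h$. In the second $W_K(x_0)\leq eW_K(x)$, and (a) applies.

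(d) The case $n=0$ is in (a). For $n\geq1$, $(-1)^n\psi_\lambda^{(n)}/n!$ is a density of $\ep^n$. Since $\psi=\psi*\psi_{1/2}$, the derivative $\psi^{(n)}$ is the convolution of $\psi$ with $n$ copies of $\psi'_{1/2}$. The weight $e^{|u|^\gamma}$ is submultiplicative, and so $\int|\psi^{(n)}|e^{|u|^\gamma}du\leq C^{n+1}$. Furthermore
\[
\log W_K(\lambda u)\leq|\lambda u|^\kappa\leq|u|^\gamma+\lambda^{\kappa\gamma/(\gamma-\kappa)}.
\]
With $\lambda=n^{1/\kappa-1/\gamma}$ the last term equals $n$, and $\N_K(\ep^n)\leq C^{n+1}e^n\lambda^{-n}/n!$. It remains to note that $1+1/\kappa-1/\gamma=s_\beta$.
\end{proof}

Part (c) makes it possible to divide by the divisors in (\ref{eq:divisor}), wherever their zeros lie, at the price of a remainder that is independent of $\ep$. Part (d) shows that every Gevrey series of order less than $s_\beta$ is a resolvent series. Note that $s_\beta\to d-3$ as $\beta\to0$.

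\subsection{Norms for formal fields}\label{ss:norms}

Fix an integer $p\geq2$ and put
\[
w_K(k)=\max\big(|k|,\,2K-|k|\big).
\]
For $Z=\ep^p\sum_ke^{ik\cdot\theta}\varphi_k$, where the $\varphi_k$ are resolvent series with coefficients in $E_\sigma$, we define
\[
\|Z\|_{K,\sigma}=h^{-p}\sum_ke^{\sigma|k|}\N_K(\varphi_k),\qquad
\|Z\|^*_{K,\sigma}=h^{-p}\sum_ke^{\sigma w_K(k)}\N_K(\varphi_k).
\]
The starred norm is the larger. It gives the weight $e^{\sigma K}$ to the harmonics with $|k|=K$ and the square of that weight to the mean, as befits a mean produced quadratically by those harmonics. It also tolerates multiplication by fields that are only bounded in the unstarred norm, because
\begin{equation}\label{eq:w}
w_K(k)\geq\max(|k|,K),\qquad w_K(k+l)\leq w_K(k)+|l| .
\end{equation}

\begin{proposition}\label{prop:lie} For $n\geq1$ and $0<\delta<\sigma\leq1$,
\[
\|\ad_\chi^nZ\|^*_{K,\sigma-\delta}\leq n!\,\big(C\delta^{-2}\|\chi\|^*_{K,\sigma}\big)^n\,\|Z\|_{K,\sigma}.
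\]
\end{proposition}
\begin{proof} As $1=r_0$, repeated use of Proposition~\ref{prop:ops}(b) gives $\N_K(\ep^p\varphi\varphi')\leq Ch^{-p}\N_K(\varphi)\N_K(\varphi')$. Cauchy's estimate in $y$ may be applied to the densities. In $\theta$ it holds for both norms, since $|k|\leq w_K(k)$. In view of (\ref{eq:w}), inequality (\ref{eq:bracket}) is then valid with starred norms for $[Y,Z]$ and $Y$, and the unstarred norm for $Z$. We iterate it as in the derivation of (\ref{eq:lie}).
\end{proof}

\section{Replacing divergent terms by analytic forcing}

\subsection{Prepared fields}

Throughout this section Assumption~\ref{ass} holds and
\begin{equation}\label{eq:pd}
(p-1)(d-5)\geq17 .
\end{equation}
We fix $\sigma_*\in(0,1/2]$ and set
\[
\alpha_K=h^{-p},\qquad q_K=h^{1-p},\qquad\eta_K=\alpha_Kq_KK^{-p-6},\qquad\sigma_K=\sigma_*+K^{-\beta}.
\]
Let $K_0$ be a large integer, with $\sigma_{K_0}\leq2\sigma_*$. Let $T=O(\ep^p)$ be a real polynomial in $\ep$, independent of $\theta$, such that
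\begin{equation}\label{eq:T}
\|T\|_{K,2\sigma_*}\leq M\alpha_K\qquad\mbox{for all }K.
\end{equation}

\begin{definition}
A formal field is {\em prepared at level $K\geq K_0$} if it is written as
\[
Z=L+T+\ep^p\sum_{K_0<j\leq K}(f_j+g_j)+R,
\]
where all the terms are real and:
\begin{itemize}
\item $f_j$ is independent of $\ep$, contains only harmonics with $|k|=j$, and $|f_j|_{\sigma_j}\leq j^{-3/2}$.
\item $g_j$ is a polynomial in $\ep$ of degree $<p$, and the sum $|g_j|_{\sigma_j}$ of the norms of its coefficients is at most $j^5q_j$.
\item $\|R\|^*_{K,\sigma_K}\leq\eta_K$.
\end{itemize}
\end{definition}

Only the remainder $R$ may diverge.

\subsection{From one level to the next}

\begin{proposition}\label{prop:step}
Let $\beta$ be small enough, depending only on $d$ and $p$. Let $K_0$ be large enough, depending on the fixed data and on $M$, but not otherwise on $T$. If $Z$ is prepared at level $K-1\geq K_0$, there are real formal fields $\chi_1,\chi_2=O(\ep^p)$, with $\|\chi_i\|^*_{K,\sigma_K}\leq1$, such that
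\[
\exp(\ad_{\chi_2})\exp(\ad_{\chi_1})Z
\]
is prepared at level $K$, with the same $T$ and the same $f_j$, $g_j$ for $j<K$.
\end{proposition}
\begin{proof} We omit the index $K$ from the norms and from $\alpha$, $q$, $\eta$. Constants $C$ do not depend on $K$ or $K_0$. We write $A\preceq B$ for $A\leq CK^{c\beta}B$, where $c$ depends only on $d$ and $p$. Finitely many such $c$ occur, and we take $\beta$ so small that $c\beta\leq1/4$ for all of them. Since $h=K^{d-4-9\beta}$, (\ref{eq:pd}) implies
\begin{equation}\label{eq:q}
q\preceq K^{-p-16}.
\end{equation}
Put $\sigma=\sigma_{K-1}$ and $\delta=(\sigma_{K-1}-\sigma_K)/2\geq\beta K^{-1-\beta}/2$, so that $\delta^{-2}\preceq K^2$.

Write $Z=L+P+R$. The bounds on $f_j$ and $g_j$ are summable. Also $W_K\leq W_{K-1}$ and $w_K\leq w_{K-1}+2$. Therefore
\[
\|P\|_\sigma\leq C\alpha,\qquad\|R\|^*_\sigma\leq C\eta .
\]

\smallskip\noindent{\em 1. Moving the poles of the mean to resonances.}
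By hypothesis $\langle R\rangle=\ep^p\int r_x\,m(x)\,dx$, where
\[
\int|m(x)|_\sigma W_{K-1}(x)\,dx\leq C\mu,\qquad\mu=e^{-2\sigma K}\eta/\alpha .
\]
Replacing $m$ by $(m+\bar m)/2$, we may assume that it is real. For $|x|>\Lambda$ we have $W_K(x)\leq\exp(-K^\beta/2)\,W_{K-1}(x)$, because $\Lambda^\kappa=K^{1+\beta}$. Hence that part of $\langle R\rangle$ has starred norm $\leq CK^{-\beta}\eta$.

Divide $[-\Lambda,\Lambda]$ into at most $CK^{1+3\beta}$ intervals of length $\leq hK^{-\beta}$. For the midpoint $x$ of each, use Assumption~\ref{ass}(ii) with $b=K/\Lambda$ and $b'=-xK/\Lambda$. The resulting $k$ has $|k\cdot v+x\,k\cdot\omega|\leq2K^{-3\beta}$, and so
\begin{equation}\label{eq:nodes}
k_1=|k|=K,\qquad\frac{K}{2\Lambda}\leq k\cdot\omega\leq\frac{2K}{\Lambda},\qquad|x_k-x|\leq4hK^{-\beta}.
\end{equation}
In particular $|x_k|\leq5\Lambda$ and, by (\ref{eq:weight}), $W_K(x_k)\leq C$. Let $S$ be the set of these vectors, and let $c_k$ be the integral of $m$ over the intervals assigned to $k$. For $z$ in such an interval, (\ref{eq:resolvent}) and Proposition~\ref{prop:ops}(a) give $\N_K(r_z-r_{x_k})\leq CK^{-\beta}$. We conclude that
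\begin{equation}\label{eq:R1}
\langle R\rangle=\ep^p\sum_{k\in S}c_kr_{x_k}+R_1,\qquad\sum_{k\in S}|c_k|_\sigma\leq C\mu,\qquad\|R_1\|^*_\sigma\leq CK^{-\beta}\eta .
\end{equation}

\smallskip\noindent{\em 2. Cancelling those poles.}
For $k\in S$ put $G_k=-(k\cdot\omega)x_k^pc_k$, so that
\[
|G_k|_\sigma\leq CK\Lambda^{p-1}|c_k|_\sigma\preceq K^pq^{-1}|c_k|_\sigma .
\]
Let $u_k=e^{ik\cdot\theta}U_k$ be given by Proposition~\ref{prop:square} with $G=G_k$, and set
\[
f_K=\sum_{k\in S}(u_k+\bar u_k),\qquad\chi_1=\ep^p\sum_{k\in S}\frac{i\,r_{x_k}}{k\cdot\omega}\,(u_k-\bar u_k).
\]
By (\ref{eq:divisor}), $[\chi_1,L]=\ep^pf_K$. The Cauchy--Schwarz inequality yields
\[
|f_K|_\sigma^2\leq4e^{2\sigma K}\,(\#S)\sum_{k\in S}|U_k|_\sigma^2\preceq K^{p+2}\frac{\eta}{\alpha q}=K^{-4}.
\]
Since $\alpha\Lambda/K\preceq q$, it follows from (\ref{eq:nodes}) that
\begin{equation}\label{eq:chi1}
|f_K|_\sigma\preceq K^{-2},\qquad\|\chi_1\|^*_\sigma\preceq qK^{-2},\qquad\delta^{-2}\|\chi_1\|^*_\sigma\preceq q .
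\end{equation}
All the elements of $S$ have first component $K$, so no two of them add up to zero. Therefore
\[
\frac12\big\langle[\chi_1,\ep^pf_K]\big\rangle=\ep^{2p}\sum_{k\in S}\frac{r_{x_k}}{k\cdot\omega}\,i[u_k,\bar u_k]=-\ep^p\sum_{k\in S}c_k(x_k\ep)^pr_{x_k}.
\]
Adding (\ref{eq:R1}), we arrive at
\begin{equation}\label{eq:cancel}
\langle R\rangle+\frac12\big\langle[\chi_1,\ep^pf_K]\big\rangle=R_1+\ep^pg',\qquad g'=\sum_{k\in S}c_k\sum_{j<p}(x_k\ep)^j .
\end{equation}
Here $|g'|_\sigma\leq C\Lambda^{p-1}\mu\preceq q$, because $\mu$ is exponentially small.

According to (\ref{eq:exp}), $\exp(\ad_{\chi_1})Z=L+P'+R'$, with $P'=P+\ep^p(f_K+g')$ and
\begin{align*}
R'&=R+\frac12[\chi_1,\ep^pf_K]-\ep^pg'+[\chi_1,P]+R_2,\\
R_2&=\sum_{n\geq1}\frac{\ad_{\chi_1}^nR}{n!}+\sum_{n\geq2}\ad_{\chi_1}^n\Big(\frac{P}{n!}+\frac{\ep^pf_K}{(n+1)!}\Big).
\end{align*}
Proposition~\ref{prop:lie} and (\ref{eq:chi1}) show that
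\begin{equation}\label{eq:osc}
\|R_2\|^*_{\sigma-\delta}\preceq q\eta+q^2\alpha\preceq\alpha q^2,\qquad\|R'-\langle R'\rangle\|^*_{\sigma-\delta}\preceq\alpha q .
\end{equation}

\smallskip\noindent{\em 3. The linear interaction.}
By (\ref{eq:cancel}), $\langle R'\rangle=R_1+\langle[\chi_1,P]\rangle+\langle R_2\rangle$. The direct bound $\alpha q$ for the middle term exceeds $\eta$ and must be improved. Only the part $P^\sharp$ of $P$ formed by the harmonics with $|k|=K$ contributes to that term. Neither $T$ nor the $f_j$, $j<K$, contain such harmonics. Consequently
\[
\|P^\sharp\|_\sigma\leq C\alpha\sum_{K_0<j<K}e^{-(\sigma_j-\sigma)K}j^5q_j\preceq\alpha qK^6 .
\]
Indeed, $q_j\leq Cq$ for $j\geq K/2$, while for $j<K/2$ the exponential is at most $\exp(-K^{1-\beta}/C)$. Applying Proposition~\ref{prop:lie} to $[\chi_1,P^\sharp]$, we obtain
\begin{equation}\label{eq:mean}
\|\langle R'\rangle-R_1\|^*_{\sigma-\delta}\preceq\alpha q^2K^6 .
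\end{equation}

\smallskip\noindent{\em 4. The oscillatory part.}
Write $R'-\langle R'\rangle=R^\flat+R_3$, where $R_3$ collects the harmonics with $|k|>K^{1+2\beta}$. As $\delta K^{1+2\beta}\geq\beta K^\beta/2$, (\ref{eq:osc}) gives
\[
\|R_3\|^*_{\sigma-2\delta}\preceq e^{-\beta K^\beta/2}\alpha q\preceq\alpha q^2 .
\]
For the harmonics in $R^\flat=\ep^p\sum_ke^{ik\cdot\theta}\varphi_k$, Assumption~\ref{ass}(i) implies
\[
|k\cdot\omega|^{-1}\preceq K^{d-1}\preceq hK^3,\qquad|x_k|/h\preceq K^4 .
\]
Use Proposition~\ref{prop:ops}(c) to write $\varphi_k=(1-x_k\ep)\tilde\varphi_k+g_k''$, making conjugate choices for $k$ and $-k$, and put
\[
\chi_2=\ep^p\sum_k\frac{e^{ik\cdot\theta}\tilde\varphi_k}{i\,k\cdot\omega},\qquad g''=\sum_ke^{ik\cdot\theta}g''_k .
\]
These fields are real and $[\chi_2,L]=\ep^pg''-R^\flat$. From (\ref{eq:osc}) and $h\alpha=q$,
\begin{equation}\label{eq:chi2}
\|\chi_2\|^*_{\sigma-\delta}\preceq q^2K^7,\qquad|g''|_{\sigma-\delta}\preceq qK^4 .
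\end{equation}
At width $\sigma-\delta$, the unstarred norms of $P'$, $R'$ and $[\chi_2,L]$ are $\preceq\alpha$. Hence (\ref{eq:exp}) and Proposition~\ref{prop:lie} give
\[
\exp(\ad_{\chi_2})(L+P'+R')=L+P'+\ep^pg''+\langle R'\rangle+R_3+R_4,
\]
with $\|R_4\|^*_{\sigma-2\delta}\preceq\alpha q^2K^9$.

\smallskip\noindent{\em 5. Conclusion.}
Set $g_K=g'+g''$ and $R''=\langle R'\rangle+R_3+R_4$, and recall that $\sigma-2\delta=\sigma_K$. By (\ref{eq:mean}), the bounds for $R_3$ and $R_4$, and (\ref{eq:q}),
\[
\|R''-R_1\|^*_{\sigma_K}\preceq\alpha q^2K^9=qK^{p+15}\eta\preceq K^{-1}\eta .
\]
Together with (\ref{eq:R1}), (\ref{eq:chi1}) and (\ref{eq:chi2}), this gives
\[
\|R''\|^*_{\sigma_K}\leq C(K^{-\beta}+K^{-3/4})\,\eta,\quad|f_K|_{\sigma_K}\leq CK^{-7/4},\quad|g_K|_{\sigma_K}\leq CK^{17/4}q .
\]
For $K_0$ large these imply the bounds required at level $K$. The bounds on $\chi_1$, $\chi_2$ and the convergence in norm of the Lie series used above follow from (\ref{eq:q}), (\ref{eq:chi1}) and (\ref{eq:chi2}).
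\end{proof}

\section{Normal forms}

\subsection{A necessary condition}

Estimates of the following kind are well known, cf.\ \cite{rs}, \cite{mp}, \cite{cms}. We include a proof adapted to our setting. In this theorem $d$ is arbitrary.

\begin{theorem}\label{th:upper}
Assume that $\omega$ is Diophantine with exponent $\tau$, that is, $|k\cdot\omega|\geq C^{-1}|k|^{-\tau}$ for $k\in\Z^d\setminus\{0\}$. Then each real analytic field $L+P$, $P=O(\ep^2)$, has a normal form that is Gevrey of order $\tau+1$. Under Assumption~\ref{ass}(i), it has one that is Gevrey of every order $s>d$.
\end{theorem}
\begin{proof} Write $L=L_0+\ep L_1$ and $P_0=P$. Recursively, put $Q_j=\langle P_j\rangle-P_j$, let $\chi_j$ be the solution with zero mean of $[\chi_j,L_0]=Q_j$, and set $L+P_{j+1}=\exp(\ad_{\chi_j})(L+P_j)$. By (\ref{eq:exp}), $Q_j$ and $P_{j+1}-P_j$ are $O(\ep^{j+2})$. The limit $L+F$ is therefore a normal form, and $F^{(n)}=P_n^{(n)}$. The construction does not involve $\tau$.

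Suppose that $|P|_\sigma\leq C|\ep|^2$ for small complex $\ep$. Fix $n\geq1$ and $|\ep|\leq\rho$. In each of the first $n$ steps we reduce the width three times by $\delta=\sigma/(6n)$: once to bound $\chi_j$, at a cost $C\delta^{-\tau}$, once for $[\chi_j,L_1]$, and once to apply (\ref{eq:lie}). As long as $|P_j|\leq C\rho^2$, we find
\[
|P_{j+1}-\langle P_j\rangle|\leq C'\big(\rho\,\delta^{-\tau-1}+\rho^2\delta^{-\tau-2}\big)|Q_j|\leq|Q_j|/2,
\]
provided that $\rho$ is a small constant times $n^{-\tau-1}$. Then $|P_{j+1}|\leq|\langle P_j\rangle|+|Q_j|=|P_j|$ and the induction proceeds. Cauchy's estimate in $\ep$ gives $|F^{(n)}|_{\sigma/2}\leq C\rho^{2-n}$.
\end{proof}

\subsection{Prescribing the normal form}

We now come to the main result. Its hypothesis on $p$ and $d$ holds for $p=2$, $d\geq22$, and for $p\geq18$, $d\geq6$.

\begin{theorem}\label{th:main}
Let $p\geq2$ and $(p-1)(d-5)\geq17$, and let $(\omega,v)$ belong to the set of full measure defined by Assumption~\ref{ass}. In either of Examples~\ref{ex:vf} and~\ref{ex:ham}, let
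\[
F=\sum_{n\geq p}\ep^nF^{(n)}(y)
\]
be any real formal field that is independent of $\theta$ and Gevrey of order $s<d-3$. Then $L+F$ is a normal form of a real analytic field $L+P$, where $P=O(\ep^p)$ is a polynomial in $\ep$. In Example~\ref{ex:vf}, if $F$ has no $\theta$-components, neither has $P$.
\end{theorem}
\begin{proof} Take $\beta$ as in Proposition~\ref{prop:step} and so small that $s<s_\beta$. Take $\sigma_*$ such that the Gevrey bounds hold in $E_{2\sigma_*}$. By Proposition~\ref{prop:ops}(d), the series
\[
\sum_{n\geq p}|F^{(n)}|_{2\sigma_*}\,\N_K(\ep^{n-p})
\]
converges, with sum bounded by a number $M$ independent of $K$. Hence every truncation $T$ of $F$ satisfies (\ref{eq:T}) with this $M$. Fix $K_0$ as in Proposition~\ref{prop:step}, and afterwards choose the degree of $T$ so large that $\|F-T\|^*_{K_0,\sigma_{K_0}}\leq\eta_{K_0}$. Then $Z_{K_0}=L+F$ is prepared at level $K_0$. The proposition provides, for all $K>K_0$, fields
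\[
Z_K=\exp(\ad_{\chi_{2,K}})\exp(\ad_{\chi_{1,K}})Z_{K-1}
\]
prepared at level $K$, with remainders $R_K$. The sum
\[
P=T+\ep^p\sum_{j>K_0}(f_j+g_j)
\]
converges at width $\sigma_*$ to a real polynomial in $\ep$.

It remains to check that $L+P$ is equivalent to $L+F$. If $\|Y\|^*_{K,\sigma_K}\leq1$, then (\ref{eq:coef}) and (\ref{eq:w}) imply
\begin{equation}\label{eq:small}
|Y^{(n)}|_{\sigma_*/2}\leq C_nh^p\Lambda^ne^{-\sigma_*K/2},
\end{equation}
and for each $n$ the right-hand side is summable in $K$. With $Y=R_K$, this shows that $Z_K\to L+P$ coefficient by coefficient.

By the BCH formula, $Z_K=\exp(\ad_{X_K})(L+F)$ with $X_K=O(\ep^p)$. The coefficient $X_K^{(n)}$ is a linear combination of iterated brackets of at most $n$ of the fields $\chi_{i,j}^{(l)}$, $l\leq n$, $j\leq K$. The numerical factors are independent of $K$ and bounded in terms of $n$. By (\ref{eq:bracket}) and (\ref{eq:small}), $X_K^{(n)}$ converges at width $\sigma_*/4$ as $K\to\infty$. The limits define a real formal field $X=O(\ep^p)$, and letting $K\to\infty$ in each coefficient we get $L+P=\exp(\ad_X)(L+F)$.

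Finally, none of the steps creates $\theta$-components in the perturbation if $F$ has none.
\end{proof}

\begin{remark}\em
In Example~\ref{ex:ham} with $D=d$ the normal form is unique, and the two theorems may be read as inclusions. For $d\geq22$, the set of series $F=O(\ep^2)$ that come from analytic Hamiltonians $L+O(\ep^2)$ contains every Gevrey class of order $s<d-3$ and is contained in every Gevrey class of order $s>d$.
\end{remark}

\begin{remark}\em
In the same setting take $F=a_1\sum_{j\geq1}(2^j)!\,\ep^{2^j}$. The Borel transform $a_1\sum_j\zeta^{2^j}$ has the unit circle as a natural boundary. Thus the formal frequencies of an analytic Hamiltonian may be Gevrey of order $1$ without being resurgent, or Borel summable in any direction.
\end{remark}

\subsection{Averaged systems}

When the number of frequencies is left free, the necessary and the sufficient conditions coincide.

\begin{theorem}\label{th:iff}
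For a real formal vector field $F(y,\ep)=O(\ep^2)$ in the variables $y$, the following are equivalent:
\begin{itemize}
\item[(a)] There are $d$, a Diophantine $\omega\in\R^d$, a vector $v\in\R^d$ and a real analytic system
\[
\frac{d}{dt}y=\ep^2f(y,\theta,\ep),\qquad\frac{d}{dt}\theta=\omega+\ep v,
\]
that has $L+F$ as a normal form.
\item[(b)] $F$ is equivalent, through a formal change of the variables $y$, to a Gevrey series.
\end{itemize}
\end{theorem}
\begin{proof} Suppose that $F$ is equivalent to a series $F'$ of Gevrey order $s$. Then $L+F$ is equivalent to $L+F'$. Choose $d\geq22$ with $d>s+3$, and apply Proposition~\ref{prop:ae} and Theorem~\ref{th:main} to $F'$ to obtain (a).

Conversely, under (a), Theorem~\ref{th:upper} gives a Gevrey normal form $L+F'$, where $F'$ has no $\theta$-components. We have $L+F=\exp(\ad_\chi)(L+F')$, and we saw in Section 2.1 that $\chi$ is independent of $\theta$. Hence $\chi$ commutes with $L$ and its $y$-component transforms $F'$ into $F$.
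\end{proof}

\begin{remark}\em
One may instead fix the frequencies and rescale the parameter. If $F(y,\ep)=O(\ep)$ is Gevrey of any order $s$, then $F(y,\ep^p)$ is Gevrey of order $s/p$. Therefore, for $d=6$ and almost every $(\omega,v)$, the field $L+F(y,\ep^p)$ is a normal form of an analytic system whenever $p\geq18$ and $p>s/3$.
\end{remark}

\subsection{Birkhoff normal forms}

Regarding $\ep$ as an additional action, as in \cite{fayad}, \cite{ff}, leads to a statement without parameters.

\begin{theorem}\label{th:bnf}
Let $d\geq22$. For almost every $(\omega_0,\omega,v)\in\R^{1+2d}$ the following holds. Given any real series $F(a,a_0)=\sum_{n\geq2}a_0^nF^{(n)}(a)$, Gevrey of order $s<d-3$ in $a_0$, there is a real analytic Hamiltonian with $d+1$ degrees of freedom for which $\{a_0=0,\,a=0\}$ is an invariant torus with Diophantine frequencies $(\omega_0,\omega)$ and Birkhoff normal form
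\[
\omega_0a_0+(\omega+a_0v)\cdot a+F(a,a_0).
\]
\end{theorem}
\begin{proof} Almost every $(\omega_0,\omega)$ is Diophantine. Apply Theorem~\ref{th:main} to Example~\ref{ex:ham} with $D=d$, $p=2$, and put $\ep=a_0$ in $H=\omega_0a_0+L+P$. Then $H=\omega_0a_0+\omega\cdot a$ up to terms of degree at least two in the actions, so the torus is invariant and has the stated frequencies. Neither $H$ nor the generator $X=O(a_0^2)$ in the proof of that theorem depends on the angle conjugate to $a_0$. Their Poisson brackets are thus those computed with $a_0$ as a parameter, and $X$ commutes with $a_0$. Hence $\exp(-\ad_X)H=\omega_0a_0+L+F$.
\end{proof}

For instance, $\omega_0a_0+(\omega+a_0v)\cdot a+\sum_{n\geq2}n!\,a_0^n$ is a Birkhoff normal form. One may also take $F=B(a_0a)$, where $B$ is any real power series in $d$ variables that starts with quadratic terms and has Gevrey order less than $d-3$.

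\begin{remark}\em\label{rem:limits}
Some hypothesis on $v$ is needed in Theorem~\ref{th:main}. If $v=0$ and $P=O(\ep^2)$, the proof of Theorem~\ref{th:upper} works with $\rho$ proportional to $n^{-(\tau+2)/2}$. For almost every $\omega$ the normal form is then Gevrey of each order greater than $(d+1)/2$, which is less than $d-3$ when $d\geq22$.

We have not determined where in $[d-3,d]$ the realization of whole Gevrey classes ceases, nor the least number of frequencies for which it occurs. The normal forms in Theorem~\ref{th:bnf} have a Hessian of rank two at the torus. Tori with nondegenerate Hessian and elliptic equilibria are not covered by our argument.
\end{remark}

\end{document}
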